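# A NORMAL SUBGROUP THEOREM FOR II₁ FACTORS OF LATTICES IN PRODUCTS OF RANK ONE GROUPS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the II₁ factors $M=L(\Gamma)$ of irreducible lattices in products of rank one groups, such as $\mathrm{PSL}_2(\mathbb Z[\sqrt2])$, $\mathrm{PSL}_2(\mathbb Z[1/p])$ and the Burger–Mozes simple groups. We prove a rigidity theorem for the $*$-homomorphisms $M\to M\overline\otimes N$ attached to a regular subfactor of $M$. It implies that every regular von Neumann subalgebra of $M$ is finite dimensional or has finite index. When $\Gamma$ has property (T), it follows that all but countably many amplifications of $M$ have no decomposition as a cocycle crossed product by an infinite group. This proves two conjectures of Fernández Quero, Ioana and Tan.

### Contents

0. Introduction
1. Preliminaries
2. Consequences of the dichotomy theorem
3. A commutativity criterion
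4. A finiteness result for representations
5. Rigidity for the dual coaction
6. The normal subgroup theorem
7. Cocycle crossed product decompositions

## §0. Introduction

**0.1** A von Neumann subalgebra $B$ of a II₁ factor $M$ is *regular* if the group $\mathcal N_M(B)$ of unitaries normalizing $B$ generates $M$. Examples are Cartan subalgebras, tensor factors, the core $B$ of a cocycle crossed product $B\rtimes_cQ$, and $L(\Sigma)\subset L(\Gamma)$ for a normal subgroup $\Sigma$ of $\Gamma$.

By Margulis' theorem, a normal subgroup of a center free irreducible higher rank lattice is trivial or has finite index ([Ma91]). V. Alekseev and R. Brugger asked, for lattices in simple Lie groups, whether regular subfactors of $L(\Gamma)$ obey the same dichotomy ([AB19]). The difficulty is that the unitaries normalizing $B$ need not be related to $\Gamma$. In fact, no separable II₁ factor was known to satisfy such a dichotomy. A. Fernández Quero, A. Ioana and H. Tan recently formulated two conjectures ([FIT26, Section 1.4]):

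(I) *There is a separable II₁ factor each of whose regular von Neumann subalgebras is finite dimensional or of finite index.*

(II) *There is a separable II₁ factor which is not the crossed product of a tracial von Neumann algebra by a cocycle action of a countably infinite group.*

In this paper we prove both.

**0.2** By a *rank one group* we mean one of the following:

- a connected simple Lie group of real rank one with trivial center;
- a topologically simple closed subgroup of $\mathrm{Aut}(T)$ acting 2-transitively on $\partial T$, where $T$ is a locally finite tree with all degrees at least 3. An example is $\mathrm{PSL}_2(\mathbb Q_p)$.

Let $G_1,\dots,G_n$ be rank one groups, with $n\ge2$. A lattice $\Gamma<G_1\times\dots\times G_n$ is *irreducible* if it projects densely to every proper subproduct. We denote by $\mathcal L$ the class of irreducible lattices which are finitely generated and whose non-trivial normal subgroups have finite index.

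By the classical normal subgroup theorems ([Ma91], [BM00], [BS06]), $\mathcal L$ contains:

- all irreducible lattices for which the $G_k$ are Lie groups, e.g. $\mathrm{PSL}_2(\mathbb Z[\sqrt2])$;
- the groups $\mathrm{PSL}_2(\mathbb Z[1/m])$, for $m\ge2$;
- all cocompact irreducible lattices in products of two tree groups, e.g. the finitely presented simple groups of Burger and Mozes.

**Theorem A (normal subgroup theorem).** *Let $\Gamma\in\mathcal L$ and $t>0$. Then every regular von Neumann subalgebra $B\subset L(\Gamma)^t$ is finite dimensional or has finite index.*

Here finite index means that $L^2(L(\Gamma)^t)$ is a finitely generated Hilbert $B$-module. The proof shows that $B$ has finite dimensional center, so the usual definitions of finite index agree.

Theorem A proves (I). It fails for quasi-regular subalgebras, as the inclusion $L(\mathrm{PSL}_2(\mathbb Z))\subset L(\mathrm{PSL}_2(\mathbb Z[1/p]))$ shows. Our method needs at least two factors, and does not answer the question of [AB19] for $\mathrm{PSL}_3(\mathbb Z)$.

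The class $\mathcal L$ contains property (T) groups, for instance the irreducible lattices in $\mathrm{PSp}(m,1)\times\mathrm{PSp}(m,1)$ with $m\ge2$. These give (II).

**Corollary B.** *Let $\Gamma\in\mathcal L$ have property (T). Then for all $t>0$ outside a countable set, $L(\Gamma)^t$ is not isomorphic to $B\rtimes_cQ$, for any trace preserving cocycle action of any countably infinite group $Q$ on any tracial von Neumann algebra $B$.*

Some values of $t$ must be excluded, since $L(\Gamma)=\mathbb C\rtimes\Gamma$.

**0.3** Earlier results exclude particular kinds of regular subalgebras. Diffuse amenable ones were ruled out for free group factors by Voiculescu ([Vo96]), and then for many other factors in [OP10], [PV14a] and [PV14b]. Drimbe, Hoff and Ioana proved that irreducible lattices in products of rank one Lie groups have prime factors ([DHI19]). Subalgebras normalized by the lattice itself were treated in [AB19] and [KP23]. The preprint [OAI26] describes the finite index bimodules over factors of property (T) lattices; we do not use it.

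The closest result is [FIT26]. It constructs amalgamated free products which are not crossed products by infinite groups, even allowing scalar or finite dimensional cocycles. General cocycles, and hence general regular subfactors, are left open there.

**0.4** Our approach comes from Ioana's proof of W\*-superrigidity for Bernoulli actions ([Io11, 0.4]), which also underlies [IPV13] and [FIT26]. An unknown decomposition $M=B\rtimes Q$ gives an embedding $bv_q\mapsto bv_q\otimes v_q$ of $M$ into $M\overline\otimes M$ ([PV10]). Ioana's idea is to determine this embedding using a known decomposition of $M$, and then to compare the two descriptions.

For a regular subfactor $B\subset M$ with $B'\cap M=\mathbb C$, the unitaries $v_q$, $q\in Q=\mathcal N_M(B)/\mathcal U(B)$, multiply only modulo $\mathcal U(B)$. So the above formula no longer defines a homomorphism. However, each representation $\sigma:Q\to\mathcal U(N)$ into a tracial von Neumann algebra gives an embedding
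$$\Delta_\sigma:M\to M\overline\otimes N,\qquad \Delta_\sigma(bv_q)=bv_q\otimes\sigma(q).$$
We analyze these embeddings without any prior information on $N$.

**Theorem C.** *Let $\Gamma\in\mathcal L$, let $B\subset M=L(\Gamma)$ be an irreducible regular subfactor, and assume that $N=\sigma(Q)''$ is a finite factor. Then there are a finite index subgroup $\Gamma_1<\Gamma$, an injective homomorphism $\phi:\Gamma_1\to\Gamma$ and a non-zero partial isometry $v\in M\overline\otimes N$ such that*
$$\Delta_\sigma(u_\gamma)\,v=v\,(u_{\phi(\gamma)}\otimes1),\qquad\forall\gamma\in\Gamma_1.$$

It follows that $Q$ has only countably many extremal characters, all finite dimensional. This forces $Q$ to be finite.

**0.5** The proof of Theorem C has three steps.

First, we induce $\Delta_\sigma$ from $\Gamma$ to the ambient product, which produces commuting subalgebras. The dichotomy theorem of Brothier, Deprez and Vaes ([BDV18]) then matches the factors of the source with those of the target. This step is in the spirit of [Po08] and [DHI19]. Its output is a semifinite algebra $\mathcal D$ with two commuting ergodic actions.

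Second, we show that $\mathcal D$ must be abelian (Theorem 3.1). For finite groups, the relation between such pairs of actions and abelian normal subgroups is known from [EG01] and [IK02]. We adapt the $R$-matrix argument of that theory, using the Galois unitary of [DC11]. The result is a $\Gamma\times\Gamma$-equivariant spectral measure on one of the groups $G_j$. It is an analogue of Furman's map on measure equivalence self-couplings ([Fu99]).

Third, we prove that this spectral measure has an atom. The tool here, and in the proof of ergodicity, is Theorem 4.2: a representation of $\Gamma$ whose associated bimodule is generated by $B$-central vectors has finite image.

*Organization of the paper.* Sections 1 and 2 contain preliminaries and consequences of [BDV18]. Sections 3 and 4 establish the two tools just mentioned. Theorem C, Theorem A and Corollary B are proved in Sections 5, 6 and 7.

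## §1. Preliminaries

All von Neumann algebras have separable predual. We fix $\Gamma\in\mathcal L$, a lattice in $\mathbf G=G_1\times\dots\times G_n$. We put $M=L(\Gamma)$ and denote its canonical unitaries by $u_\gamma$.

**1.1 The lattice.** Each $G_k$ is unimodular, non-discrete and topologically simple, and contains a discrete copy of $\mathbb F_2$. It is weakly amenable and has property (S) ([BDV18, Examples D]). It also has the Howe–Moore property ([HM79], [BM00]): in a unitary representation, a vector fixed by an unbounded subgroup is fixed by $G_k$.

For $I\subset[n]=\{1,\dots,n\}$ put $G_I=\prod_{k\in I}G_k$. A non-trivial closed normal subgroup of $G_I$ contains some $G_k$, so it is neither compact nor abelian. Also, $G_I$ has no proper closed subgroup of finite index. If $I\ne\emptyset$, the projection $\Gamma\to G_I$ is injective, since its kernel is normal of infinite index. We omit this projection from the notation. If $I\neq[n]$, every finite index subgroup of $\Gamma$ is dense in $G_I$.

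Let $G$ be one of these groups and $P$ a von Neumann algebra. For $F\in L^\infty(G)\overline\otimes P$ and $f\in C_c(G)$, the element $\int f(h)F(\,\cdot\,h)\,dh$ is a norm continuous function on $G$. Consequently, if $h\mapsto F(\,\cdot\,h)$ is norm continuous, then $F$ has a unique norm continuous representative, and we may evaluate $F$ at points.

Let $\emptyset\ne I\ne[n]$, and let $\Gamma$ act on $(P,\tau)$ preserving the trace. Following [CP13] and [BBHP22], we call $x\in P$ *$I$-continuous* if $\|\gamma_m\cdot x-x\|_2\to0$ whenever $\gamma_m\to e$ in $G_I$. Such elements form a $\Gamma$-invariant von Neumann subalgebra, on which the action extends continuously to $G_I$.

**1.1.1 Lemma.** *Let $\emptyset\ne I\ne[n]$.*

*(1) If all $I$-continuous elements of $P$ are scalar, then every $F\in L^\infty(G_I)\overline\otimes P$ satisfying $F(\gamma g)=\gamma\cdot F(g)$ is scalar.*

*(2) For the conjugation action of $\Gamma$ on $M$, all $I$-continuous elements are scalar. In particular, $M$ is a factor.*

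*Proof.* (1) After convolving on the right, we may assume that $F$ is norm continuous. Its values are then $I$-continuous, hence scalar. So $F$ is a continuous function invariant under a dense subgroup, and is constant.

(2) Let $\Sigma$ be the normal subgroup of those $s\in\Gamma$ whose centralizer in $G_I$ is open. If $\Sigma$ were non-trivial, it would be finitely generated and dense in $G_I$. Then $G_I$ would have open center, which is false. So $\Sigma=\{e\}$.

Let $x=\sum x_su_s$ be $I$-continuous, with $x_s\ne0$. There is an open neighborhood $O$ of $e$ in $G_I$ such that $|x_{\gamma^{-1}s\gamma}|\ge|x_s|/2$ for $\gamma\in\Gamma\cap O$. Thus $\{\gamma^{-1}s\gamma:\gamma\in\Gamma\cap O\}$ is finite. By density, so is $\{g^{-1}sg:g\in O\}$. Hence $s\in\Sigma$. ∎

**1.2 Crossed products and bimodules.** Let $(N,\tau)$ be tracial. Put $\mathcal M=\mathbb B(\ell^2\Gamma)\overline\otimes N$, acting on $L^2(M\overline\otimes N)$, with its usual trace $\mathrm{Tr}$. Let $\rho$ be the right regular representation of $\Gamma$, so that $\mathcal M\cap\rho(\Gamma)'=M\overline\otimes N$. For $a\in\mathcal M_+$, the sum $T(a)=\sum_{s\in\Gamma}\rho_sa\rho_s^*$ lies in the extended positive cone of $M\overline\otimes N$, and
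$$\tau(T(a))=\mathrm{Tr}(a).\tag{1.a}$$

Let $\Gamma\curvearrowright Y$ preserve a $\sigma$-finite measure. We use the standard model
$$\mathcal P:=(L^\infty(Y)\rtimes\Gamma)\overline\otimes N=\{F\in L^\infty(Y)\overline\otimes\mathcal M:\ F(sy)=\rho_sF(y)\rho_s^*\},$$
in which $M\overline\otimes N$ consists of the constant functions. The trace of $\mathcal P$ is $\mathrm{tr}(F)=\int_Y\langle F(y)\hat1,\hat1\rangle\,dy$. The larger algebra $L^\infty(Y)\overline\otimes\mathcal M$ carries the trace $\int\otimes\mathrm{Tr}$, again denoted by $\mathrm{Tr}$.

We write $M_I=L^\infty(G_I)\rtimes\Gamma$. The group $G_I$ acts on $M_I\overline\otimes N$ by $\beta_g(F)=F(\,\cdot\,g)$, with fixed point algebra $M\overline\otimes N$. For positive $F$ we have
$$\int\beta_g(F)\,dg=\int F(g)\,dg\quad\text{and}\quad\tau\Big(\int\beta_g(F)\,dg\Big)=\mathrm{tr}(F).\tag{1.b}$$
An element of $M'\cap M_I$ is an equivariant function with values in $\rho(\Gamma)''$. So Lemma 1.1.1 gives
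$$M'\cap M_I=\mathbb C,\qquad\text{for }I\ne[n].\tag{1.c}$$

A unitary representation $\kappa$ of $\Gamma$ gives a $\mathcal P$-bimodule $\mathcal H_\kappa=\kappa\otimes L^2(\mathcal P)$. Here $u_s$ acts on the left by $\kappa(s)\otimes u_s$, while $L^\infty(Y)\overline\otimes N$ and the right action involve only the second leg. We have $\mathcal H_\kappa\otimes_{\mathcal P}\mathcal H_{\kappa'}\cong\mathcal H_{\kappa\otimes\kappa'}$ and $\overline{\mathcal H_\kappa}\cong\mathcal H_{\bar\kappa}$. For a measure preserving action $\Gamma\curvearrowright Z$,
$$\mathcal H_{L^2(Z)}\cong L^2\big((L^\infty(Z\times Y)\rtimes\Gamma)\overline\otimes N\big).$$

Put $\mathcal H_I=\mathcal H_{L^2(G_I)}$, dropping braces for singletons. Since $\Gamma$ is discrete in $\mathbf G$, the bimodule $\mathcal H_{[n]}$ is a multiple of $\mathcal H_{\ell^2\Gamma}\cong L^2(L^\infty(Y)\overline\otimes\mathcal M,\mathrm{Tr})$.

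**1.3 The dichotomy theorem.** Let $\Phi_k:\mathcal P\to\mathcal P\overline\otimes L(G_k)$ be the coaction $\Phi_k(du_s)=du_s\otimes\lambda_s$, where $d\in L^\infty(Y)\overline\otimes N$. Let $p\in\mathcal P$ be a non-zero projection with $\mathrm{tr}(p)<\infty$, and let $A\subset p\mathcal Pp$ be a von Neumann subalgebra with unit $p$. We say that:

- $A$ is *$k$-embedded* if $p\mathcal H_kp$ has a non-zero $A$-central vector;
- $A$ is *$k$-amenable* if $\Phi_k(p)(\mathcal P\overline\otimes\mathbb B(L^2G_k))\Phi_k(p)$ has a $\Phi_k(A)$-central positive functional $\Omega$ with $\Omega\circ\Phi_k=\mathrm{tr}$ on $p\mathcal Pp$.

An amenable $A$ is $k$-amenable: extend the trace, and average over the unitary groups of an increasing generating sequence of finite dimensional subalgebras. By 1.1, the following locally compact version of the Popa–Vaes dichotomy [PV14b] applies.

**1.3.1 Theorem [BDV18, Theorem F].** *If $A$ is $k$-amenable, then $A$ is $k$-embedded or $\mathcal N_{p\mathcal Pp}(A)''$ is $k$-amenable.*

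**1.4 Irreducible regular subfactors.** Let $B\subset M$ be a regular subfactor with $B'\cap M=\mathbb C$. Put $Q=\mathcal N_M(B)/\mathcal U(B)$ and choose representatives $v_q$. Then $L^2(M)=\bigoplus_{q}L^2(B)v_q$. In particular, $Q$ is countable and $[M:B]=|Q|$.

For a unitary representation $\sigma$ of $Q$, let $\mathcal K_\sigma=\sigma\otimes L^2(M)$ be the $M$-bimodule on which $bv_q$ acts on the left by $\sigma(q)\otimes bv_q$. Its space of $B$-central vectors is $\sigma\otimes\hat1$.

Call an $M$-bimodule *$B$-generated* if it is generated by its $B$-central vectors. In any bimodule, $Q$ acts on the $B$-central vectors by $\sigma(q)\xi=v_q\xi v_q^*$. Since $B'\cap M=\mathbb C$, such vectors satisfy $\langle\xi x,\eta y\rangle=\langle\xi,\eta\rangle\tau(y^*x)$ for $x,y\in M$. So the $B$-generated bimodules are exactly the $\mathcal K_\sigma$. This class is closed under sub-bimodules, direct sums, conjugates and Connes tensor products.

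Finally, suppose that $\sigma$ takes values in $\mathcal U(N)$. Let $e_q$ be the projection onto $L^2(B)v_q$ and put $V=\sum_qe_q\otimes\sigma(q)\in\mathcal U(\mathcal M)$. Then
$$\Delta_\sigma(x)=V(x\otimes1)V^*\tag{1.d}$$
defines the trace preserving embedding $M\to M\overline\otimes N$ from 0.4.

## §2. Consequences of the dichotomy theorem

We now combine the information that Theorem 1.3.1 gives for different $k$. Call a unital subalgebra $P\subset M\overline\otimes N$ *nowhere $k$-amenable* if $M\overline\otimes N\overline\otimes\mathbb B(L^2G_k)$ has no $\Phi_k(P)$-central state which is normal on $\Phi_k(M\overline\otimes N)$.

**2.1 Lemma.** *Let $P\subset M\overline\otimes N$ be a unital von Neumann subalgebra.*

*(1) If the normalizer of $P$ has trivial relative commutant, then $P$ is either $k$-amenable or nowhere $k$-amenable.*

*(2) If $P$ is $k$-amenable for all $k$, then $\mathcal M$ has a $P$-central state.*

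*Proof.* (1) Let $\Omega$ be a $\Phi_k(P)$-central state with $\Omega\circ\Phi_k=\tau(h\,\cdot)$. Then $h$ commutes with $P$. Replacing $\Omega$ by a countable convex combination of its conjugates under the normalizer, we may assume that $h$ has full support. Put $h_m=\Phi_k((h+\frac1m)^{-1/2})$. Any weak\* limit point of the functionals $\Omega(h_m\cdot h_m)$ shows that $P$ is $k$-amenable.

(2) By Fell's absorption principle, $\mathcal H_k\otimes_{M\overline\otimes N}\overline{\mathcal H_k}$ is a multiple of $\mathcal H_k$. By [PV14a, Proposition 2.4], $k$-amenability therefore means that $L^2(M\overline\otimes N)$ is weakly contained in $\mathcal H_k$ as an $(M\overline\otimes N)$-$P$-bimodule. Connes tensor products preserve weak containment. Hence $L^2(M\overline\otimes N)$ is weakly contained in $\mathcal H_{[n]}$, which is a multiple of $L^2(\mathcal M)$. Since $\mathcal M$ is the basic construction for $N\subset M\overline\otimes N$, the same proposition gives the conclusion. ∎

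Let $A\subset p\mathcal Pp$ be as in 1.3. We say that $A$ is *fully $k$-embedded* if the $A$-$\mathcal P$-bimodule $pL^2(\mathcal P)$ is contained in a multiple of $p\mathcal H_k$.

**2.2 Lemma.** *(1) If $A$ is fully $k$-embedded for all $k\in I$, then $p\mathcal H_Ip$ has a non-zero $A$-central vector. If $I=[n]$, then $A$ commutes with a non-zero projection $q\le p$ in $L^\infty(Y)\overline\otimes\mathcal M$ with $\mathrm{Tr}(q)<\infty$.*

*(2) $A$ is fully $k$-embedded in each of the following cases:*

- *(a) $A$ is $k$-embedded, and its normalizer has trivial relative commutant in $p\mathcal Pp$;*
- *(b) $A$ is amenable and commutes with a nowhere $k$-amenable subalgebra $P\subset M\overline\otimes N$;*
- *(c) $Y=G_I$ and $k\in I$.*

*Proof.* (1) Tensoring the given inclusions one after the other, we embed $pL^2(\mathcal P)$ into a multiple of $p\mathcal H_I$. A non-zero coordinate $\xi$ of the image of $p$ is $A$-central. If $I=[n]$, we may take $\xi\in L^2(L^\infty(Y)\overline\otimes\mathcal M)$ and let $q$ be a spectral projection of $\xi\xi^*$.

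(2) The largest sub-bimodule of $pL^2(\mathcal P)$ contained in a multiple of $p\mathcal H_k$ has the form $zL^2(\mathcal P)$, where the projection $z\in p\mathcal Pp$ commutes with the normalizer of $A$. Suppose that $r=p-z\ne0$. Then $Ar$ is not $k$-embedded. Indeed, if $0\ne\xi\in r\mathcal H_kr$ is $A$-central, the polar part of $y\mapsto\xi y$ is a non-zero bimodular map $rL^2(\mathcal P)\to p\mathcal H_k$.

In case (a) we have $r=p$, a contradiction. In case (b), $Pr$ commutes with $Ar$, so it is $k$-amenable by Theorem 1.3.1. If $\Omega$ is the corresponding functional, the restriction of $\Omega(\Phi_k(r)\cdot\Phi_k(r))$ to $M\overline\otimes N\overline\otimes\mathbb B(L^2G_k)$ contradicts the assumption on $P$. In case (c), the $\Gamma$-space $G_k\times G_I$ is isomorphic to the product of $G_I$ with a trivial $\Gamma$-space. So $\mathcal H_k$ is a multiple of $L^2(\mathcal P)$. ∎

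**2.3 Corollary.** *(1) Every amenable regular subalgebra of $M^t$ is finite dimensional.*

*(2) Let $B\subset M$ be diffuse and regular. There is a set $I\ne[n]$ such that $B'\cap M_I$ contains a non-zero projection of finite trace, and $B$ is nowhere $k$-amenable for all $k\notin I$.*

*Proof.* Write $M^t=p(M\otimes\mathbb M_l(\mathbb C))p$. This algebra is not $k$-amenable. Otherwise, since it is a corner of a factor, the functional $\Omega$ would extend to a $\Phi_k(M\otimes\mathbb M_l(\mathbb C))$-central one. This would give a $\Gamma$-invariant mean on $L^\infty(G_k)$. By density, its restriction to the uniformly continuous functions would be $G_k$-invariant, but $G_k$ is not amenable.

By Theorem 1.3.1 and Lemma 2.2(2)(a), a $k$-amenable regular subalgebra is thus fully $k$-embedded. If a subalgebra is fully $k$-embedded for all $k$, then by Lemma 2.2(1) it commutes with a non-zero finite rank projection, so it has a finite dimensional direct summand. If it is also regular, its normalizer acts ergodically on its center, so it is finite dimensional. This proves (1).

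For (2), let $I$ be the set of $k$ for which $B$ is fully $k$-embedded, and apply Lemmas 2.1(1) and 2.2(1). ∎

**2.4 Corollary.** *Let $B\subset M$ and $C=B'\cap(L^\infty(Y)\rtimes\Gamma)$. Assume either that $B$ is nowhere $k$-amenable for all $k$, or that $Y=G_I$ and $B$ is nowhere $k$-amenable for all $k\notin I$. Then $pCp$ is of type I for every projection $p\in C$ of finite trace.*

*Proof.* Otherwise a corner of $pCp$ contains a hyperfinite II₁ factor $A$. By Lemma 2.2, $A$ embeds into $q(L^\infty(Y)\overline\otimes\mathbb B(\ell^2\Gamma))q$ for some $q$ of finite trace. This is impossible, as the latter algebra is finite of type I. ∎

## §3. A commutativity criterion

In this section $G=G_I$, with $I\ne\emptyset$. For the next theorem we only use that $G$ is unimodular and has no non-trivial closed normal subgroup which is compact or abelian.

**3.1 Theorem.** *Let $\mathcal D$ be a von Neumann algebra with a faithful normal semifinite trace $\mathrm{tr}$. Let $\beta$ be a continuous action of $G$ on $\mathcal D$ such that*
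$$\int_G\beta_g(x)\,dg=\mathrm{tr}(x)1,\qquad\forall x\in\mathcal D_+.\tag{3.a}$$
*Assume that some group $H$ of automorphisms commuting with $\beta$ satisfies $\mathcal D^H=\mathbb C$. Then $\beta$ is isomorphic to the right translation action of $G$ on $L^\infty(G)$.*

*Proof.* By (3.a), both $\beta$ and $H$ preserve $\mathrm{tr}$. Let $b_g$ and $w_\alpha$, for $\alpha\in H$, be the implementing unitaries on $\mathcal K=L^2(\mathcal D)$. Denote by $\lambda_g$ and $r_g$ the left and right translations on $L^2(G)$. By (3.a), the formulas
$$U(x\otimes y)(g)=\beta_g(x)y,\qquad U'(x\otimes y)(g)=x\beta_g(y)\qquad(x,y\in\mathcal D\cap\mathcal K)$$
define isometries $U:\mathcal K\otimes\mathcal K\to L^2(G)\otimes\mathcal K$ and $U':\mathcal K\otimes\mathcal K\to\mathcal K\otimes L^2(G)$.

The isometry $U$ commutes with the right action of $\mathcal D$ on the last leg. For $a\in\mathcal D$, write $\beta(a)\in L^\infty(G)\overline\otimes\mathcal D$ for the function $g\mapsto\beta_g(a)$. Then
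$$\begin{aligned}U(w_\alpha\otimes w_\alpha)&=(1\otimes w_\alpha)U,&U(a\otimes1)&=\beta(a)U,\\ U(b_g\otimes1)&=(r_g\otimes1)U,&U(1\otimes b_g)&=(\lambda_g\otimes b_g)U.\end{aligned}\tag{3.b}$$

*Claim 1.* $U$ is unitary.

*Proof of claim 1.* The projection $UU^*$ belongs to $\mathbb B(L^2G)\overline\otimes\mathcal D$ and is fixed by $\mathrm{id}\otimes H$. So it equals $P\otimes1$. By (3.b), $P$ commutes with right translations and with the functions $g\mapsto\omega(\beta_g(a))$, for $\omega\in\mathcal D_*$. By (3.a), the kernel of $\beta$ is compact, hence trivial. So these functions separate points and generate $L^\infty(G)$. Thus $P=1$. □

In leg notation, the unitaries $U_{13}U_{23}$ and $U_{23}U_{13}$ send $x\otimes y\otimes z$ to the functions
$$(g,h)\mapsto\beta_g(x)\beta_h(y)z\qquad\text{and}\qquad(g,h)\mapsto\beta_h(y)\beta_g(x)z.$$
The unitary $U_{13}U_{23}(U_{23}U_{13})^*$ belongs to $\mathbb B(L^2(G\times G))\overline\otimes\mathcal D$ and is fixed by $\mathrm{id}\otimes H$. Hence there is a unitary $R$ on $L^2(G\times G)$ with
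$$U_{13}U_{23}=R_{12}U_{23}U_{13}.\tag{3.c}$$
Exchanging the first two legs gives $R_{21}=R^*$. By (3.b), $R$ commutes with all $r_g\otimes r_h$, so $R\in L(G)\overline\otimes L(G)$. Also by (3.b), $R$ commutes with all $\lambda_g\otimes\lambda_g$.

*Claim 2.* $R=1$.

*Proof of claim 2.* Put $(W\xi)(g,h)=\xi(g,gh)$. Then $\Delta_G(x)=W^*(x\otimes1)W$ is the comultiplication $\lambda_g\mapsto\lambda_g\otimes\lambda_g$ of $L(G)$. The identity $\beta_g(x)\beta_{gh}(y)=\beta_g(x\beta_h(y))$ says that $U_{13}U_{23}=W_{12}^*U_{13}U'_{12}$.

On $\mathcal K^{\otimes4}$, this formula and (3.c) give
$$U_{14}U_{24}U_{34}=W_{12}^*R_{13}U_{34}U_{14}U'_{12}=W_{12}^*R_{13}W_{12}\,U_{34}U_{14}U_{24}.$$
Applying (3.c) twice gives instead $U_{14}U_{24}U_{34}=R_{23}R_{13}\,U_{34}U_{14}U_{24}$. Therefore
$$(\Delta_G\otimes\mathrm{id})(R)=R_{23}R_{13}.\tag{3.d}$$

Since $\Delta_G$ is symmetric, the unitaries $R_{13}$ and $R_{23}$ commute. So the slices $(\omega\otimes\mathrm{id})(R)$ generate an abelian von Neumann algebra $\mathcal S\subset L(G)$. It is normalized by all $\lambda_g$, because $R$ commutes with $\lambda_g\otimes\lambda_g$. Hence $\{g:\lambda_g\in\mathcal S\}$ is a closed abelian normal subgroup of $G$, and is trivial.

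As $R_{21}=R^*$, we have $R\in\mathcal S\overline\otimes\mathcal S$. View $R$ as an $\mathcal S$-valued function on the spectrum of the second copy of $\mathcal S$. By (3.d), almost every value $x$ satisfies $\Delta_G(x)=x\otimes x$. Such a unitary is of the form $\lambda_g$ ([Ey64]). Thus almost every value is $1$. □

Claim 2 shows that $\mathcal D$ is abelian. We can now decompose $U$ over the spectrum of $\mathcal D$, acting on the last leg, as a field of unitaries $U_\omega:\mathcal K\to L^2(G)$. By (3.b), almost every $\omega$ satisfies $U_\omega\mathcal DU_\omega^*\subset L^\infty(G)$ and $U_\omega b_gU_\omega^*=r_g$ for all $g$. The inclusion is an equality, since $\mathcal D$ is maximal abelian in $\mathbb B(\mathcal K)$. ∎

We identify a non-degenerate $*$-homomorphism $\Pi:C_0(G)\to\mathcal M$ with the corresponding spectral measure on $G$.

**3.2 Corollary.** *Let $\mathcal D\subset M_I\overline\otimes N$ be a $\beta$-invariant unital von Neumann subalgebra. Assume that:*

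- *(i) $\mathcal D^\beta=\mathbb C$, and $\mathcal D$ contains a non-zero projection of finite trace;*
- *(ii) some group of automorphisms of $\mathcal D$ commuting with $\beta$ acts ergodically;*
- *(iii) for each $k\notin I$, $\mathcal D$ commutes with a nowhere $k$-amenable subalgebra of $M\overline\otimes N$.*

*Then there are an equivariant isomorphism $\iota:L^\infty(G)\to\mathcal D$ and a spectral measure $\Pi$ on $G$, with values in $\mathcal M$, such that for $f\in C_0(G)$, $s\in\Gamma$ and Borel sets $S\subset G$,*
$$\iota(f)(g)=\Pi(f(\,\cdot\,g))\qquad\text{and}\qquad\rho_s\Pi(S)\rho_s^*=\Pi(Ss^{-1}).$$
*Moreover, $\Pi$ commutes with a non-zero projection of finite trace in $\mathcal M$.*

*Proof.* The supremum of the finite trace projections of $\mathcal D$ is $\beta$-invariant, so $\mathrm{tr}$ is semifinite on $\mathcal D$. Condition (3.a) follows from (1.b) and $\mathcal D^\beta=\mathbb C$. So Theorem 3.1 provides $\iota$.

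For $f\in C_0(G)$, we may evaluate $\iota(f)$ at points, by 1.1. Put $\Pi(f)=\iota(f)(e)$. The first formula follows from equivariance, and implies that $\Pi$ is non-degenerate. The second follows by taking $g=s$.

Let $p\in\mathcal D$ be a non-zero projection of finite trace. By Lemma 2.2(2)(b,c), the abelian algebra $\mathcal Dp$ is fully $k$-embedded for all $k$. So $\mathcal D$ commutes with a non-zero projection $q\in L^\infty(G)\overline\otimes\mathcal M$ of finite trace. Almost every $q(g)$ has finite trace and commutes with $\Pi$. ∎

## §4. A finiteness result for representations

In this section and the next, $B\subset M$ is an irreducible regular subfactor. If $B=L(\Sigma)$ for a normal subgroup $\Sigma$, then $\mathcal H_\kappa$ is $B$-generated exactly when $\kappa$ is trivial on $\Sigma$. In that case $\kappa$ has finite image. We show that this conclusion holds for every $B$.

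**4.1 Lemma.** *$B$ is nowhere $k$-amenable, for every $k$.*

*Proof.* Let $I$ be given by Corollary 2.3(2), and suppose that $I\ne\emptyset$. Put $\mathcal D=B'\cap M_I$. Then $\mathcal D^\beta=B'\cap M=\mathbb C$. The group $\mathcal N_M(B)$ acts on $\mathcal D$, commutes with $\beta$, and is ergodic by (1.c).

Corollary 3.2, with $N=\mathbb C$, gives a spectral measure $\Pi$ acting on $\ell^2\Gamma$. It commutes with $B$ and with a non-zero finite rank projection. So it has an atom $p_0=\Pi(\{g\})\ne0$. The projections $\rho_sp_0\rho_s^*=\Pi(\{gs^{-1}\})$ are mutually orthogonal. By (1.a), $\mathrm{Tr}(p_0)\le1$. Thus the II₁ factor $B$ commutes with a rank one projection, which is absurd. ∎

**4.2 Theorem.** *Let $\kappa$ be a unitary representation of $\Gamma$. If the $M$-bimodule $\mathcal H_\kappa$ is $B$-generated, then $\ker\kappa$ has finite index in $\Gamma$.*

*Proof.* Suppose not. Then $\kappa$ is faithful, so its Gaussian action $\Gamma\curvearrowright Y$ is free and probability measure preserving. Put $D=L^\infty(Y)$, $\mathcal P=D\rtimes\Gamma$ and $C=B'\cap\mathcal P$. Let $\mathcal A$ be the commutant of the right action of $M$ on $L^2(\mathcal P)$. We will compare two tensor product decompositions of $\mathcal A$.

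The Koopman representation $L^2(Y)$ is contained in a direct sum of tensor products of $\kappa$ and $\bar\kappa$. By 1.4, $L^2(\mathcal P)=\mathcal H_{L^2(Y)}$ is $B$-generated. Therefore $L^2(\mathcal P)\cong L^2(C)\otimes L^2(M)$ as a $C$-$M$-bimodule, and
$$C'\cap\mathcal A\cong C^{\mathrm{op}}\overline\otimes M\quad\text{is finite.}\tag{4.a}$$
On the other hand, $\mathcal A\cong\mathbb B(L^2(D))\overline\otimes M$, with $D$ acting on the first leg.

By Lemma 4.1 and Corollary 2.4, $C$ has a non-zero abelian projection $p$. Lemma 2.2 applies to $pCp$, and $D\overline\otimes\mathbb B(\ell^2\Gamma)$ is the basic construction for $D\subset\mathcal P$. We can thus use Popa's intertwining theorem ([Po06, Theorem 2.1]). After shrinking $p$, it gives a projection $q\in D$, a unital normal $*$-homomorphism $\psi:pCp\to Dq$, and a non-zero partial isometry $v\in p\mathcal Pq$ with $xv=v\psi(x)$ for $x\in pCp$.

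Put $D_0=\psi(pCp)$ and
$$R=D_0'\cap q\mathcal Pq,\qquad\mathcal R=D_0'\cap q\mathcal Aq,\qquad r=v^*v\in R.$$
Conjugation by $v$ identifies $r\mathcal Rr$ with a corner of $(C'\cap\mathcal A)p$. By (4.a), $r$ is a finite projection in $\mathcal R$. It also identifies $rRr$ with a corner of $(C'\cap\mathcal P)p$. Since $C'\cap\mathcal P$ is finite and contains $B$ unitally, $rRr$ is of type II₁.

Choose a non-zero projection $z\in\mathcal Z(R)$ on which the center valued trace of $r$ is bounded below. Then $Rz$ is of type II₁, and $z$ is a finite sum of projections subequivalent to $r$. So $z$ is finite in $\mathcal R$. By freeness, $Dq$ is maximal abelian in $R$, so $z\in Dq$. Therefore
$$z\mathcal Rz=\big((D_0z)'\cap\mathbb B(L^2(Dz))\big)\overline\otimes M.$$

It follows that $(D_0z)'\cap\mathbb B(L^2(Dz))$ is a finite type I algebra with center $D_0z$. Its maximal abelian subalgebra $Dz$ contains a non-zero abelian projection $z'$, and then $Dz'=D_0z'$. But now $z'Rz'$ commutes with $Dz'$, so it equals $Dz'$. This contradicts the fact that $Rz$ is of type II₁. ∎

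## §5. Rigidity for the dual coaction

We now prove Theorem C. Let $N=\sigma(Q)''$ be a finite factor and write $\pi_\gamma=\Delta_\sigma(u_\gamma)$. An element of $M\overline\otimes N$ commuting with $\Delta_\sigma(B)=B\otimes1$ lies in $1\otimes N$. Hence
$$\pi(\Gamma)'\cap(M\overline\otimes N)=1\otimes\mathcal Z(N)=\mathbb C.\tag{5.a}$$

**5.1 Lemma.** *Let $N_0\subset M\overline\otimes N$ be a von Neumann subalgebra normalized by $\pi(\Gamma)$, with $E_{\Delta_\sigma(M)}(N_0)=\mathbb C$. Then $N_0$ commutes with $\pi(\Gamma_0)$, for some finite index normal subgroup $\Gamma_0<\Gamma$.*

*Proof.* View $L^2(M\overline\otimes N)$ as an $M$-bimodule, using $\Delta_\sigma$ on both sides. It is generated by the $B$-central vectors $1\otimes N$. Let $\kappa$ be the representation $\mathrm{Ad}\,\pi$ on $L^2(N_0)$. The hypothesis says that $x\otimes a\mapsto x\Delta_\sigma(a)$ is a bimodular isometry from $\mathcal H_\kappa$ into $L^2(M\overline\otimes N)$. Now apply Theorem 4.2. ∎

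**5.2 Lemma.** *Let $i\in[n]$. All $i$-continuous elements are scalar, both for the action $\mathrm{Ad}\,\pi$ on $M\overline\otimes N$ and for the action $\mathrm{Ad}\,\rho$ on $\pi(\Gamma)'\cap\mathcal M$.*

*Proof.* Let $N_0$ be the algebra of $i$-continuous elements for the first action. The expectation onto $\Delta_\sigma(M)$ is equivariant, so it maps $N_0$ to $\mathbb C$ by Lemma 1.1.1(2). By Lemma 5.1, a finite index subgroup of $\Gamma$ acts trivially on $N_0$. This subgroup is dense in $G_i$, so all of $\Gamma$ acts trivially. By (5.a), $N_0=\mathbb C$.

Let $J$ be the canonical conjugation on $L^2(M)$. By (1.d), $\pi(\Gamma)'\cap\mathcal M=V(JMJ\overline\otimes N)V^*$, which is a finite factor. For $x\in Bv_q$ we have $JxJe_r=e_{rq^{-1}}JxJ$, and thus
$$V^*(JxJ\otimes1)V=JxJ\otimes\sigma(q).$$
So the conjugate linear isomorphism $JxJ\otimes y\mapsto x\otimes\bar y$ onto $M\overline\otimes\bar N$ sends $V^*\rho_sV$ to $\Delta_{\bar\sigma}(u_s)$. The second assertion is therefore the first one for $\bar\sigma$. ∎

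**5.3 Proposition.** *There are $j\in[n]$, a homomorphism $\delta:\Gamma\to G_j$ and a spectral measure $\Pi$ on $G_j$, with values in $\mathcal M$, such that:*

*(1) $\delta$ is injective, and maps finite index subgroups to dense subgroups;*

*(2) $\mathrm{Ad}(\pi_\gamma\rho_s)(\Pi(S))=\Pi(\delta(\gamma)Ss^{-1})$, for all $\gamma,s\in\Gamma$ and Borel sets $S\subset G_j$;*

*(3) $\Pi$ commutes with a non-zero element of $\mathcal M_+$ of finite trace.*

*Proof.* We start by inducing to $\mathbf G$. Let $P$ be any of the algebras $M\overline\otimes N$, $M_j\overline\otimes N$ and $\mathcal M$. Put
$$\mathrm{Ind}(P)=\{F\in L^\infty(\mathbf G)\overline\otimes P:\ F(\gamma h)=\pi_\gamma F(h)\pi_\gamma^*\},$$
with the trace preserving action $\alpha_h(F)=F(\,\cdot\,h)$ of $\mathbf G$. Identify $X=\Gamma\backslash\mathbf G$ with a Borel fundamental domain, so that $\mathrm{Ind}(P)=P\overline\otimes L^\infty(X)$. Define the cocycle $c:X\times\mathbf G\to\Gamma$ by $xh=c(x,h)(x\cdot h)$.

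For each $i$, choose a discrete subgroup $F_i\cong\mathbb F_2$ of $G_i$ and a countable dense subgroup $\Lambda_i<G_i$ containing it. Put
$$\Lambda=\Lambda_1\times\dots\times\Lambda_n,\qquad\hat N=N\overline\otimes(L^\infty(X)\rtimes\Lambda),$$
and let $w_\lambda\in\hat N$ be the canonical unitaries. The unitaries $\hat\pi_\lambda=\pi_{c(\cdot,\lambda)}w_\lambda\in M\overline\otimes\hat N$ form a representation of $\Lambda$ which implements $\alpha$. With these as canonical unitaries,
$$M\overline\otimes\hat N=\mathrm{Ind}(M\overline\otimes N)\rtimes_\alpha\Lambda,$$
and likewise for $M_j\overline\otimes\hat N$ and $\hat{\mathcal M}=\mathbb B(\ell^2\Gamma)\overline\otimes\hat N$.

By 1.1, the dense subgroup $\Lambda$ is ICC. Hence the relative commutant of $\hat\pi(\Lambda)$ in $M\overline\otimes\hat N$ is $\mathrm{Ind}(M\overline\otimes N)^\alpha$, which is $\mathbb C$ by (5.a). We apply Sections 2 and 3, with $\hat N$ in place of $N$, to the commuting algebras $P_i=\hat\pi(\Lambda_i)''$.

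*Claim 1.* For each $i$, there is $j(i)$ such that $P_i$ is nowhere $j(i)$-amenable.

*Proof of claim 1.* Otherwise Lemma 2.1 gives a $P_i$-central state on $\hat{\mathcal M}$. Let $1_t$, for $t\in\Gamma$, be the minimal projections of $\ell^\infty(\Gamma)$, and put $p_t=V(1_t\otimes1)V^*$. By (1.d), $\pi_\gamma p_t\pi_\gamma^*=p_{\gamma t}$. So
$$f\mapsto\Big(h\mapsto\sum_{t\in\Gamma}f(t^{-1}h)p_t\Big)$$
is a unital embedding of $L^\infty(\mathbf G)$ into $\mathrm{Ind}(\mathcal M)$, equivariant for right translations. We obtain an $F_i$-invariant mean on $L^\infty(\mathbf G)$. This is impossible, since $F_i$ is discrete and non-amenable. □

Let $\mathcal D_i\subset\mathrm{Ind}(M_{j(i)}\overline\otimes N)$ be the algebra of elements fixed by $\alpha(G_k)$ for all $k\ne i$. It commutes with $P_k$, for $k\ne i$.

*Claim 2.* Each $\mathcal D_i$ contains a non-zero projection of finite trace, and $i\mapsto j(i)$ is a bijection.

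*Proof of claim 2.* Choose $a_k\in F_k\setminus\{e\}$. The abelian algebra $A=\{\hat\pi_{a_k}:k\ne i\}''$ commutes with $P_i$. By Lemma 2.2, there is a non-zero $A$-central vector $\xi\in L^2(M_{j(i)}\overline\otimes\hat N)$.

Let $E$ be the trace preserving expectation onto $\mathrm{Ind}(M_{j(i)}\overline\otimes N)$. Then $E(\xi\xi^*)^{1/2}$ is a non-zero $L^2$-vector fixed by each $\alpha_{a_k}$, $k\neq i$. By the Howe–Moore property, it is fixed by each such $G_k$. One of its spectral projections is the required projection.

For $k\ne i$, this projection is a $P_k$-central vector in $\mathcal H_{j(i)}$. Its vector state shows that $P_k$ fails to be nowhere $j(i)$-amenable. Thus $j(k)\ne j(i)$. □

Put $j=j(1)$ and $\mathcal D=\mathcal D_1$. On $\mathcal D$ we have the commuting actions $\alpha$ of $\mathbf G$ and $\beta$ of $G_j$. Their fixed point algebras are as follows.

- $\mathcal D^\beta$ consists of the $\mathrm{Ad}\,\pi$-equivariant functions $G_1\to M\overline\otimes N$.
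- $\mathcal D^\alpha=\pi(\Gamma)'\cap(M_j\overline\otimes N)$ consists of the $\mathrm{Ad}\,\rho$-equivariant functions $G_j\to\pi(\Gamma)'\cap\mathcal M$.

Both are trivial, by Lemmas 5.2 and 1.1.1(1). Together with Claim 2, this verifies the hypotheses of Corollary 3.2. We obtain $\iota:L^\infty(G_j)\to\mathcal D$ and a spectral measure $\hat\Pi$. Since $\hat\Pi(f)=\iota(f)(e)$, it takes values in $\mathrm{Ind}(\mathcal M)$.

An automorphism of $L^\infty(G_j)$ commuting with right translations is a left translation. So $\alpha_h(\iota(f))=\iota(f(\delta(h)^{-1}\,\cdot\,))$, for a continuous homomorphism $\delta:\mathbf G\to G_j$ which factors through $G_1$. Its image is dense because $\mathcal D^\alpha=\mathbb C$. By simplicity, it is injective on $G_1$. This gives (1).

For $f\in C_0(G_j)$ we have $\alpha_h(\hat\Pi(f))=\hat\Pi(f(\delta(h)^{-1}\,\cdot\,))$. By 1.1, we may define $\Pi(f)=\hat\Pi(f)(e)\in\mathcal M$. Then
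$$\hat\Pi(f)(h)=\Pi(f(\delta(h)^{-1}\,\cdot\,)),\qquad\forall h\in\mathbf G.$$
Thus $\Pi$ is non-degenerate. Taking $h=\gamma$, and using the $\rho$-equivariance of $\hat\Pi$, we get (2).

Finally, $\hat\Pi$ commutes with a non-zero finite trace projection in $\hat{\mathcal M}$, hence with its expectation $a\in\mathrm{Ind}(\mathcal M)$. Almost every value of $a$ has finite trace and commutes with $\Pi$. This gives (3). ∎

*Proof of Theorem C.* Let $j$, $\delta$ and $\Pi$ be as in Proposition 5.3. Let $N_0$ be the algebra of elements of $M\overline\otimes N$ commuting with $\Pi$. It is normalized by $\pi(\Gamma)$.

*Claim 1.* $N_0$ commutes with $\pi(\Gamma_0)$, for a finite index normal subgroup $\Gamma_0<\Gamma$.

*Proof of claim 1.* By Lemma 5.1, it suffices to show that $\tau(x\pi_\gamma)=0$ for $x\in N_0$ and $\gamma\ne e$. For $f\in C_c(G_j)$, define $\tilde f\in M_j\overline\otimes N$ by $\tilde f(g)=\Pi(f(\,\cdot\,g))$. Since $\int\tilde f(g)\,dg=(\int f)1$, we have
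$$\mathrm{tr}(\tilde fy)=\tau(y)\int f,\qquad\forall y\in M\overline\otimes N.$$
As $\delta(\gamma)\ne e$, there is a non-zero $f\ge0$ whose support is disjoint from its left translate by $\delta(\gamma)$. Then $\tilde f\pi_\gamma\tilde f=0$. Since $x$ commutes with $\tilde f$, we get $\tau(x\pi_\gamma)\int f^2=\mathrm{tr}(\tilde fx\pi_\gamma\tilde f)=0$. □

*Claim 2.* There is $g\in G_j$ with $\Pi(\{g\})\ne0$ and $g^{-1}\delta(\Gamma_0)g\subset\Gamma$.

*Proof of claim 2.* Let $a$ be an element as in 5.3(3). By (1.a) and 5.3(2), $T(a)\in L^1(N_0)$. After compressing $a$ by a spectral projection of $T(a)$, we may assume that $T(a)$ is bounded and $a\ne0$.

Fix $\gamma\in\Gamma_0$ and put $a_s=\mathrm{Ad}(\pi_\gamma\rho_s)(a)$. These positive elements commute with $\Pi$ and have bounded sum. For a Borel set $S$, the element $T(a\Pi(S))$ lies in $N_0$, so it commutes with $\pi_\gamma$. Hence
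$$a\Pi(S)\le T(a\Pi(S))=\sum_{s\in\Gamma}a_s\Pi(\delta(\gamma)Ss^{-1}).\tag{5.b}$$

Choose a refining sequence $(\mathcal E_m)$ of countable Borel partitions of $G_j$ which separates points. Multiply (5.b) by $\Pi(S)$ and sum over $S\in\mathcal E_m$. This yields
$$a\le\sum_{s\in\Gamma}a_s\Pi(Z_{s,m}),\qquad\text{where }Z_{s,m}=\bigcup_{S\in\mathcal E_m}\big(S\cap\delta(\gamma)Ss^{-1}\big).$$
As $m\to\infty$, the sets $Z_{s,m}$ decrease to $Z_s=\{g:\delta(\gamma)g=gs\}$. By dominated convergence, $a\le\sum_sa_s\Pi(Z_s)$. So $a=a\Pi(\bigcup_sZ_s)$.

Since this holds for every $\gamma\in\Gamma_0$, we get $a=a\Pi(Z)$, where $Z=\{g:g^{-1}\delta(\Gamma_0)g\subset\Gamma\}$. By 5.3(1), $\delta(\Gamma_0)$ has trivial centralizer. So an element $g\in Z$ is determined by the homomorphism $g^{-1}\delta(\cdot)g:\Gamma_0\to\Gamma$. As $\Gamma_0$ is finitely generated, $Z$ is countable. The claim follows. □

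Put $p_0=\Pi(\{g\})$ and $\phi(\gamma)=g^{-1}\delta(\gamma)g$, for $\gamma\in\Gamma_0$. By 5.3(2), the unitaries $y_\gamma=\pi_\gamma\rho_{\phi(\gamma)}$ commute with $p_0$, and the projections $\rho_sp_0\rho_s^*$ are mutually orthogonal.

Every $x\in p_0\mathcal Mp_0$ commutes with $\Pi$. So $T(x)=\sum_s\rho_sx\rho_s^*$ belongs to $N_0$ and commutes with $y_\gamma$. Then so does $x=p_0T(x)p_0$. Since $\mathcal M$ is a factor, $y_\gamma p_0=\chi(\gamma)p_0$ for a homomorphism $\chi:\Gamma_0\to\mathbb T$.

The group $\Gamma_1=[\Gamma_0,\Gamma_0]$ is a non-trivial normal subgroup of $\Gamma$, so it has finite index. Any non-zero $\xi\in p_0L^2(M\overline\otimes N)$ satisfies $\pi_\gamma\xi=\xi(u_{\phi(\gamma)}\otimes1)$ for all $\gamma\in\Gamma_1$. We take for $v$ the polar part of $\xi$. ∎

## §6. The normal subgroup theorem

We first treat irreducible subfactors, and then reduce Theorem A to this case.

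**6.1 Theorem.** *Every irreducible regular subfactor $B\subset M$ has finite index.*

*Proof.* We have to show that $Q$ is finite. Let $\chi$ be an extremal character of $Q$. Its GNS representation $\sigma$ generates a finite factor $N$. Let $\Gamma_1$, $\phi$ and $v$ be given by Theorem C, and put
$$\mathcal E_\phi=\ell^2\big((\Gamma\times\Gamma)/\{(\gamma,\phi(\gamma)):\gamma\in\Gamma_1\}\big).$$
This is an $M$-bimodule of right dimension $[\Gamma:\Gamma_1]$.

With the left action of $\Delta_\sigma(M)$ and the right action of $M\otimes1$, the space $L^2(M\overline\otimes N)$ is the bimodule $\mathcal K_\sigma$. The assignment $(t,s)\mapsto\pi_tv(u_s^*\otimes1)$ defines a non-zero bounded bimodular map $\mathcal E_\phi\to\mathcal K_\sigma$. By 1.4, there is a non-zero subrepresentation $\sigma_0\subset\sigma$ such that $\mathcal K_{\sigma_0}$ embeds into $\mathcal E_\phi$.

The right dimension of $\mathcal K_{\sigma_0}$ is $\dim\sigma_0$. So $\sigma_0$ is finite dimensional, and we may take it irreducible. Since $\sigma$ is factorial, $\chi$ is the normalized trace of $\sigma_0$.

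There are countably many pairs $(\Gamma_1,\phi)$, and each $\mathcal E_\phi$ contains only finitely many inequivalent $\mathcal K_{\sigma_0}$ with $\sigma_0$ irreducible. So $Q$ has countably many extremal characters, all finite dimensional. The regular character is an integral of extremal characters, hence dominates a positive multiple of one of them. Thus $\ell^2(Q)$ has a non-zero finite dimensional subrepresentation, and $Q$ is finite. ∎

*Proof of Theorem A.* Let $B\subset M^t$ be regular and infinite dimensional. The abelian algebra $Z=\mathcal Z(B'\cap M^t)$ contains $\mathcal Z(B)$ and is normalized by $\mathcal N_{M^t}(B)$. By Corollary 2.3(1), it is finite dimensional. The normalizer of $B$ permutes its minimal projections transitively.

Let $z$ be one of them. Then $Bz\subset zM^tz$ is a regular II₁ subfactor whose relative commutant is a factor. It suffices to show that this subfactor has finite index. Regularity of an inclusion of II₁ factors is preserved by amplification. So we may assume that $t=1$, and that both $B$ and $B^c=B'\cap M$ are factors.

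Now $M_0=B\vee B^c\cong B\overline\otimes B^c$ is an irreducible regular subfactor. By Theorem 6.1, the group $Q_0=\mathcal N_M(M_0)/\mathcal U(M_0)$ is finite. It remains to show that $B^c$ is finite dimensional.

Let $I$ be given by Corollary 2.3(2) for $B$, and put $C=B'\cap M_I\supset B^c$. By (1.c), the finite group $Q_0$ acts ergodically on $M_0'\cap M_I=(B^c)'\cap C$. So this algebra is finite dimensional, and therefore so is $\mathcal Z(C)$. By Corollary 2.4, $C$ has a non-zero type I summand. Hence there is a central projection $z_0\in C$ such that $Cz_0\cong\mathbb B(\mathcal K)$, for some Hilbert space $\mathcal K$.

The commutant of the finite factor $B^cz_0$ in $\mathbb B(\mathcal K)$ is finite dimensional. So $B^c$ is of type I, hence finite dimensional. ∎

## §7. Cocycle crossed product decompositions

Theorem A leaves only decompositions with finite dimensional core. We exclude these using the triple comultiplication of [Io11, Lemma 10.9] and the following form of Connes' separability argument.

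**7.1 Lemma [Io11, Lemma 10.6].** *Let $P$ and $\tilde P$ be separable II₁ factors, where $P$ has property (T). Consider the normal, not necessarily unital, embeddings $\theta:P\to\tilde P$ with $\theta(P)'\cap\theta(1)\tilde P\theta(1)=\mathbb C\theta(1)$. Then the numbers $\tau(\theta(1))$ form a countable set.*

*Proof of Corollary B.* Put $\tilde M=M\overline\otimes M\overline\otimes M^{\mathrm{op}}$. Let $S$ be the set of $d>0$ for which there is an irreducible unital embedding $M\to\tilde M^d$. Since $M$ has property (T), Lemma 7.1, applied to the matrix algebras over $\tilde M$, shows that $S$ is countable.

Suppose that $M^t=B\rtimes_cQ$, with $Q$ infinite. We will show that $t^2\in\mathbb Q\cdot S$.

The subalgebra $B$ is regular of infinite index, so it is finite dimensional by Theorem A. The group $Q$ permutes its minimal central projections transitively. Let $z$ be one of them and let $H$ be its stabilizer. Then $zM^tz=Bz\rtimes_cH$, and $Bz$ is a matrix algebra. Multiplying the canonical unitaries by unitaries of $Bz$, we can make them commute with $Bz$. The cocycle then becomes a scalar cocycle $\omega$. Thus $M^s$ is isomorphic to the twisted group algebra $P=L_\omega(H)$, for some $s\in\mathbb Qt$.

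Let $F$ be the set of elements of $H$ with finite conjugacy class. It is an amenable normal subgroup, so $L_\omega(F)\subset P$ is amenable and regular. By Corollary 2.3(1), $F$ is finite.

Consider the unital embedding
$$\Delta:P\to P\overline\otimes P\overline\otimes P^{\mathrm{op}},\qquad\Delta(v_h)=v_h\otimes v_h\otimes(v_h^*)^{\mathrm{op}}.$$
If an element commutes with $\Delta(P)$, the absolute values of its Fourier coefficients are invariant under diagonal conjugation by $H$. So the relative commutant of $\Delta(P)$ lies in a twisted group algebra of the finite group $F^3$. In particular, it has a minimal projection, and the trace $r$ of this projection is rational.

Cutting by this projection gives an irreducible unital embedding $M^s\to\tilde M^{rs^3}$. Amplifying by $1/s$, we obtain $rs^2\in S$. Hence $t^2\in\mathbb Q\cdot S$. ∎
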